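\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\ins}{\mathrm{int}}
\newcommand{\cut}{\mathrm{cut}}

\title{Strict Matrix Balancing in $L_p$ Norms:\\
Tight Bounds for Osborne's Iteration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Osborne's iteration (1960) preconditions a square matrix by repeatedly choosing an index and rescaling its row and column to equal norms. Ostrovsky, Rabani and Yousefi (2016) bounded its running time in $L_p$ norms under a weak stopping condition, which aggregates the error over all indices. We study the strict condition, under which the norms of every row and its column must agree within a factor $e^{\eps}$. Let $\rho$ be the logarithm of the largest such ratio in the input. For $n\times n$ matrices and every $p\in[1,\infty]$ we prove the following.
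\begin{enumerate}
\item A deterministic threshold rule for choosing indices reaches strict balance in $O(n^3\log(\rho/\eps)+n^2/(p\eps))$ steps. The best previous bound for finite $p$ was $\tilde O(n^9/\eps^2)$.
\item This is optimal up to a constant factor. The same lower bound holds for every order of the indices.
\item The original round-robin iteration reaches strict balance in $O(n^3\log(n\rho/\eps)+n^2\log(n/\eps)/(p\eps))$ rounds. To our knowledge, no polynomial bound was known for it in any norm.
\item Weak balance in $L_1$ takes $O(n^3\log(2+n\rho)+n^{3/2}/\eps)$ steps, and the second term is optimal. The previous bound was $O(n^{3/2}\log(w/\eps)/\eps)$, where $w\ge e^\rho$ is the sum of the entries divided by the smallest non-zero one.
\end{enumerate}
\end{abstract}

\section{Introduction}

A real $n\times n$ matrix is \emph{balanced} in a norm if, for each $i$, its $i$th row and $i$th column have the same norm. Balancing a matrix $A$ means finding a positive diagonal matrix $D$ for which $DAD^{-1}$ is balanced. This keeps the eigenvalues and tends to make their computation more stable. The standard method is due to Osborne~\cite{osborne} and to Parlett and Reinsch~\cite{parlett}. A \emph{step} of it changes one entry of $D$ so that one row-column pair becomes balanced. The original algorithm performs \emph{rounds} of $n$ steps in a fixed cyclic order.

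Two stopping conditions have been studied (see Definition~\ref{def:approx}). The \emph{weak} one compares the total error with the total weight of the matrix, so it says nothing about light rows. The \emph{strict} one asks that every row-column pair be nearly balanced. The bounds below involve $w=\sum_{ij}|a_{ij}|/\min\{|a_{ij}|:a_{ij}\ne0\}$ and the initial imbalance $\rho$, which is at most $\ln w$.

For weak balancing in $L_1$, Ostrovsky, Rabani and Yousefi~\cite{ORY16} showed that a greedy order takes
\begin{equation}\label{eq:ory}
O\left(\min\{\eps^{-2}\log w,\ \eps^{-1}n^{3/2}\log(w/\eps)\}\right)
\end{equation}
steps, that the original order takes $O(\eps^{-2}n\log w)$ rounds, and that every order may need $\Omega(1/\sqrt\eps)$ steps. Altschuler and Parrilo~\cite{AP} obtained near-linear running time for a random order. Cai, Altschuler and Diakonikolas~\cite{CAD} did so for the original order. Their bound is $O(\eps^{-1}\min\{\eps^{-1},d\}\log w)$ rounds, where $d$ is the diameter of the graph of $A$, and it holds for the $\ell_1$ form of the weak condition.

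Less is known about strict balancing. In $L_\infty$, Schulman and Sinclair~\cite{SS} proved a bound of $O(n^3\log(n\rho/\eps))$ steps for a randomized two-phase order. It is within a factor $\log n$ of the $\Omega(n^3)$ bound for the directed cycle~\cite{chen}. They conjectured that choosing indices cyclically instead of randomly has little effect on the rate. For finite $p$, the only polynomial bound we know of is $O(\eps^{-2}n^9\log(wn/\eps)\log w/\log n)$ steps (for $p=1$), for a specially designed order~\cite{ORY18}. Neither result covers the original algorithm. Methods from convex programming achieve logarithmic dependence on $1/\eps$~\cite{KKS,CMTV,ALOW}, but they are not implementations of Osborne's iteration. For the related Sinkhorn iteration, Wang~\cite{wang} recently proved the sharp $O(1/\eps)$ rate, with a constant that grows linearly in the logarithmic range of the entries.

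We determine the worst-case number of steps of the best order. For strict balancing in $L_p$ it is
\[
\Theta\left(n^3\log\frac{\rho}{\eps}+\frac{n^2}{p\,\eps}\right)
\]
simultaneously in all four parameters (Theorems~\ref{thm:threshold} and~\ref{thm:lower}). For finite $p$ this improves the dependence on $n$ and $\eps$ in~\cite{ORY18}, and reduces the dependence on $w$ to an additive $\log\log w$ term. For $p=\infty$ it removes the randomness and the $\log n$ gap in~\cite{SS}. We also improve the second bound in~\eqref{eq:ory} to $O(n^3\log(n\log w)+n^{3/2}/\eps)$ throughout the range $\eps\le n^{-3/2}$ in which it is relevant, and we show that the term $n^{3/2}/\eps$ is optimal (Theorems~\ref{thm:weak} and~\ref{thm:lower}).

We then prove that the original algorithm strictly balances every irreducible matrix in polynomially many steps, in every $L_p$ norm including $L_\infty$ (Theorem~\ref{thm:original}). For fixed $n$ the bound is optimal in $\rho$, $\eps$ and $p$. In general it exceeds the lower bound by a factor $O(n\log(n/\eps))$, and we do not close this gap. In particular, whether the cyclic order matches the bound of~\cite{SS} remains open. For weak balancing to moderate accuracy, the bound of~\cite{CAD} can be much better than ours.

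The analyses in~\cite{ORY16,AP,CAD} follow the sum of the entries, which is insensitive to light rows. We use instead the monotonicity of the iteration and a flow argument that bounds how far one-directional steps can move the scaling. Separating raising steps from lowering steps is an idea of~\cite{SS}. Our accounting by the last step at each node is familiar from chip-firing~\cite{BLS}. The round-robin order mixes both directions, and we analyze it with a random walk that runs backwards through the execution. This walk is modeled on random-turn tug-of-war~\cite{PSSW}; see~\cite{ANP} for convergence rates of a related dynamics on undirected graphs. One of our estimates for the walk, and our lower bound for cycles, adapt the quadratic argument used for the overhang problem~\cite{PPTWZ}.

The proofs of the lemmas of Section~\ref{sec:original} are collected in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

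\paragraph{The problem.}
As in~\cite{ORY16}, the matrix $A$ is non-negative with zero diagonal. We keep this convention for $p=\infty$, whereas~\cite{SS} also allows diagonal entries. The digraph $G_A$ has an arc $(i,j)$ of weight $a_{ij}$ for each of the $m$ non-zero entries. We assume that $n\ge2$ and that $A$ is irreducible, that is, $G_A$ is strongly connected. Arithmetic is exact, and $1/p=0$ when $p=\infty$.

For $x\in\RR^n$ put $b_{ij}(x)=a_{ij}e^{x_i-x_j}$. Let $r_i(x)$ and $c_i(x)$ be the $L_p$ norms of the $i$th row and column of this matrix, and put
\[
u_i(x)=\frac12\ln\frac{c_i(x)}{r_i(x)},\qquad f(x)=\sum_{i,j}b_{ij}(x).
\]
When $p=1$, the $i$th coordinate of $\nabla f$ is $r_i-c_i$.

\begin{definition}\label{def:approx}
The \emph{imbalance} at $x$ is $\max_i|\ln(c_i/r_i)|=2\|u(x)\|_\infty$, and $\rho$ is the imbalance at $0$. The scaled matrix is \emph{strictly $\eps$-balanced} if its imbalance is at most $\eps$. For $p=1$ it is \emph{weakly $\eps$-balanced} if $\|\nabla f\|_2\le\eps f$. The \emph{$\ell_1$ form} of the weak condition is $\|\nabla f\|_1\le\eps f$.
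\end{definition}

For $p=1$, strict $\eps$-balance gives $|c_i-r_i|\le\eps(c_i+r_i)$, and so $\|\nabla f\|_1\le2\eps f$.

\paragraph{The iteration.}
It starts at $x=0$. A step at $i$ adds $u_i(x)$ to $x_i$, after which $u_i=0$. We call $u_i(x)$ the \emph{size} of the step; it may be negative. The new coordinate is
\begin{equation}\label{eq:update}
x_i+u_i(x)=\tfrac12\ln\big\|(a_{ji}e^{x_j})_j\big\|_p-\tfrac12\ln\big\|(a_{ij}e^{-x_j})_j\big\|_p .
\end{equation}
The right side does not involve $x_i$, is non-decreasing in the other coordinates, and grows by $s$ if they all grow by $s$. We call these properties \emph{monotonicity}. They imply that moving each of the other coordinates by at most $M$ changes $u_i$ by at most $M$.

We use three standard reductions. Replacing $(A,x)$ by $(A^{\mathsf T},-x)$ reverses the sign of $u$. For finite $p$, the $L_p$ iteration on $A$ is the $L_1$ iteration on $(a_{ij}^p)$, with $x$ and $u$ multiplied by $p$. Finally, the outcome of a fixed finite sequence of steps in $L_p$ tends to its outcome in $L_\infty$ as $p\to\infty$.

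\begin{lemma}[{\cite[Lemmas 1--3]{ORY16}}]\label{lem:ory}
Let $p=1$ and $f^*=\min f$. A step at $i$ decreases $f$ by $(\sqrt{c_i}-\sqrt{r_i})^2$. The \emph{greedy} step, which maximizes this quantity, decreases $f$ by at least $\|\nabla f\|_2^2/(4f)$. At every point, $f-f^*\le\frac n2\|\nabla f\|_1$.
\end{lemma}

\paragraph{A bound on displacement.}
All our upper bounds rest on the next lemma. Its bound does not depend on the entries of $A$.

\begin{lemma}\label{lem:disp}
Let $0<\delta\le M$, and suppose that $u_i(x)\le M$ for all $i$. If $y$ is obtained from $x$ by finitely many steps, each of size greater than $\delta$, then for all $i$,
\[
0\le y_i-x_i\le 8n\left(nM+\frac1p\ln\frac{2M}{\delta}\right).
\]
\end{lemma}

\begin{proof}
By the reductions it suffices to treat $p=1$. For a set $U$ of nodes, write $\inn_y(U)$, $\out_y(U)$ and $\ins_y(U)$ for the total weight at $y$ of the arcs entering $U$, leaving $U$ and inside $U$. Put $\gamma=1-e^{-\delta}$. We first show that if every node of $U$ has been moved, then
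\begin{equation}\label{eq:cut}
\inn_y(U)\ge\out_y(U)+\gamma\,\ins_y(U).
\end{equation}
A node $i\in U$ is balanced right after its last step. From then on its incoming arcs only gain weight and its outgoing arcs only lose weight. If $j$ is moved after that step, an arc between $i$ and $j$ changes by at least $\gamma$ times its weight at $y$. Hence $c_i(y)-r_i(y)$ is at least $\gamma$ times the weight at $y$ of the arcs joining $i$ to nodes with a later last step. Summing over $U$ gives~\eqref{eq:cut}.

Put $h=y-x$ and $\eta=\max_ih_i$, and assume $\eta>0$. Since~\eqref{eq:cut} fails for $U=[n]$, some node has $h_i=0$. So there are a non-empty proper subset $U$ and a number $g\ge\eta/n$ such that $h_i\ge h_j+g$ whenever $i\in U$ and $j\notin U$. All nodes of $U$ have been moved.

Draw a random path using the weights at $x$. Its arc number $0$ enters $U$ and is chosen with probability proportional to its weight. While the path is at a node $i\in U$, it continues along $(i,j)$ with probability $b_{ij}(x)/r_i(x)$. It stops on leaving $U$. Define
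\[
\phi_s(e)=\inn_x(U)\,e^{-2Ms}\Pr[\text{arc number $s$ is $e$}].
\]
We claim that $\sum_{s\le t}\phi_s(e)\le b_e(x)$ for every $t$ and every arc $e$. For arcs entering $U$ this is an equality. For $i\in U$, induction on $t$ gives
\[
\sum_{s\le t}\phi_s(i,j)\le e^{-2M}\,\frac{b_{ij}(x)}{r_i(x)}\,c_i(x)\le b_{ij}(x).
\]

Give an arc $(i,j)$ with $i\in U$ the price $\gamma e^{h_i-h_j}$ if $j\in U$, and $e^{h_i-h_j}$ otherwise. The right side of~\eqref{eq:cut} is the sum of the weights at $x$ times the prices. Let $L=\max\{2n,\lceil1/M\rceil\}$, and consider arcs number $1,\dots,L$ of the path. If one of them leaves $U$, its price is at least $e^g$. Otherwise, by the inequality of arithmetic and geometric means, their total price is at least $\gamma Le^{-\eta/L}\ge\gamma Le^{-g/2}$. Therefore
\[
e^{-g}\,\inn_x(U)\ \ge\ \inn_y(U)\ \ge\ \inn_x(U)\,e^{-2ML}\min\{e^g,\ \gamma Le^{-g/2}\}.
\]
Here $\inn_x(U)>0$ by irreducibility. Also $ML\le2nM+1$, and $\gamma L\ge\delta/(2M)$, as one checks separately for $\delta\le1$ and $\delta>1$. It follows that
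\[
g\le4ML+2\ln(2M/\delta)\le8nM+8\ln(2M/\delta).
\]
Since $\eta\le ng$, the lemma is proved.
\end{proof}

\section{Threshold Balancing}\label{sec:threshold}

Algorithm~\ref{alg:threshold} halves the imbalance in each phase. It performs the large positive steps first and the large negative steps second. Ties may be broken arbitrarily.

\begin{algorithm}[ht]
\caption{ThresholdBalance($A,\eps$)}\label{alg:threshold}
\begin{algorithmic}[1]
\State $x\gets0$, $M\gets\rho/2$
\While{$M>\eps/2$}
\State \textbf{while} some $u_i(x)>M/2$ \textbf{do} perform a step at $i$
\State \textbf{while} some $u_i(x)<-M/2$ \textbf{do} perform a step at $i$
\State $M\gets M/2$
\EndWhile
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:threshold}
Let $p\in[1,\infty]$ and $0<\eps\le\rho/2$. Algorithm~\ref{alg:threshold} produces a strictly $\eps$-balanced matrix, and performs $O(n^2\log(\rho/\eps)+n/(p\eps))$ steps at each index. The total number of steps is therefore
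\[
O\left(n^3\log\frac\rho\eps+\frac{n^2}{p\,\eps}\right).
\]
\end{theorem}

\begin{proof}
We show that $\|u\|_\infty\le M$ at the start of each phase. This holds initially. A step in line~3 sets one $u_i$ to zero and, by monotonicity, decreases no other $u_j$. So line~3 ends with $-M\le u_j\le M/2$ for all $j$. A step in line~4 sets one $u_i$ to zero and increases no other $u_j$. So line~4 ends with $\|u\|_\infty\le M/2$.

Apply Lemma~\ref{lem:disp} with $\delta=M/2$ to line~3, and its transposed version to line~4. In each of these loops a coordinate moves by $O(n^2M+n/p)$ in total, always in the same direction and by more than $M/2$ per step. Hence both loops terminate, and the phase performs $O(n^2+n/(pM))$ steps at each index. There are $\lceil\log_2(\rho/\eps)\rceil$ phases, and their values of $1/M$ sum to at most $4/\eps$.
\end{proof}

For finite $p$, maintain the $p$th powers of the norms and a list of the indices that exceed the threshold. A step then costs time proportional to the degree of its node. The total is $O(m(n^2\log(\rho/\eps)+n/(p\eps)))$ arithmetic operations, counting a root as one operation.

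For the weak condition it is better to finish greedily.

\begin{theorem}\label{thm:weak}
Let $p=1$ and $0<\eps\le1$. Run Algorithm~\ref{alg:threshold} with accuracy $1/(2n)$, and continue with greedy steps. A weakly $\eps$-balanced matrix is reached within
\[
O\left(n^3\log(2+n\rho)+\frac{n^{3/2}}{\eps}\right)
\]
steps. In particular, $O(n^3\log(n\log w)+n^{3/2}/\eps)$ steps suffice.
\end{theorem}

\begin{proof}
The first part takes $O(n^3\log(2+n\rho))$ steps and ends with $\|\nabla f\|_1\le f/n$. By Lemma~\ref{lem:ory}, $f\le2f^*$ from then on. Scale $A$ so that $f^*=1$, and put $\Delta=f-1$. A greedy step decreases $\Delta$ by at least $\|\nabla f\|_1^2/(8n)\ge\Delta^2/(2n^3)$, and so increases $1/\Delta$ by at least $1/(2n^3)$. After $\lceil n^{3/2}/\eps\rceil$ greedy steps, $\Delta\le2n^{3/2}\eps$. Until the matrix is weakly $\eps$-balanced, each further step decreases $\Delta$ by at least $\eps^2/4$. There can be at most $8n^{3/2}/\eps$ such steps.
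\end{proof}

\section{Round-Robin Balancing}\label{sec:original}

We now turn to the original algorithm, with no thresholds and no phases.

\begin{theorem}\label{thm:original}
Let $p\in[1,\infty]$ and $0<\eps\le\min\{1,\rho\}$. Put $\Lambda=\min\{\log(n/\eps),\,n\log n\}$. After
\[
O\left(n^3\log\frac{n\rho}{\eps}+\frac{n^2\Lambda}{p\,\eps}\right)
\]
rounds of the round-robin iteration, the matrix is strictly $\eps$-balanced, and it stays so.
\end{theorem}

Until the last paragraph of the proof, $p=1$. Number the steps $\tau=1,2,\dots$. Let $c_\tau$ and $r_\tau$ be the column and row sums of the node of step $\tau$ just before that step. The size of the step is $v_\tau=\frac12\ln(c_\tau/r_\tau)$, and we call $\ell_\tau=\ln c_\tau$ its \emph{level}.

Suppose that $|v_\tau|\le M$ throughout some round $t_0$. Between consecutive steps at a node, every other node is moved exactly once. By monotonicity, $|v_\tau|\le M$ for all later steps, and $\|u\|_\infty\le M$ from the end of round $t_0$ on. Call a step after round $t_0$ \emph{fast} if $v_\tau>3M/4$. Our aim is to bound the number of rounds needed to replace $M$ by $7M/8$.

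\paragraph{The backward walk.}
Consider a step $\tau>n$ at node $i$. Let $(b_{jk})$ be the matrix right after step $\tau-n$, and let $W$ be the common sum of its $i$th row and column. For $j\ne i$ let $\tau_j$ be the step at $j$ between $\tau-n$ and $\tau$. Then
\begin{equation}\label{eq:sums}
c_\tau=\sum_jb_{ji}e^{v_{\tau_j}},\qquad r_\tau=\sum_jb_{ij}e^{-v_{\tau_j}}.
\end{equation}
The walk leaves $\tau$ by one of the following \emph{moves}, one for each arc at $i$. Each move $e$ has a probability $P_e$ and an \emph{increment} $\xi_e$. Put $\alpha_\tau=\ln(c_\tau/W)$.
\begin{itemize}
\item An arc $(j,i)$ gives an \emph{in-move} to $\tau_j$, with $P_e=b_{ji}e^{v_{\tau_j}}/(2c_\tau)$ and $\xi_e=v_{\tau_j}$.
\item An arc $(i,j)$ gives an \emph{out-move} to $\tau_j$, with $P_e=b_{ij}/(2W)$ and $\xi_e=-\alpha_\tau$.
\end{itemize}
Each of the two kinds has total probability $1/2$. A move goes back by fewer than $n$ steps, so the walk skips no round. For a move $e$ from $\tau$ to $\sigma$, let $\hat b_e$ be the weight of its arc between the steps $\sigma$ and $\tau$, and put $\beta_e=e^{v_\sigma}\hat b_e$. We write $\EE_\tau$ for expectation over the move out of $\tau$.

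\begin{lemma}[the walk]\label{lem:walk}
Let $\tau$ be a step after round $t_0$.
\begin{enumerate}
\item[(a)] $v_\tau\le\EE_\tau[v_\sigma]$, where $\sigma$ is the next step visited.
\item[(b)] The moves out of $\tau$ satisfy $P_e=\beta_ee^{-\xi_e}/(2c_\tau)$, $|\xi_e|\le M$ and $\EE_\tau[\xi]\ge0$.
\item[(c)] The moves into $\tau$ satisfy $\sum_e\beta_e=2c_\tau$.
\item[(d)] If $\tau$ is fast, then $\EE_\tau[\xi\mid\text{in-move}]\ge\alpha_\tau\ge M/2$.
\end{enumerate}
\end{lemma}

By (a), it is enough to show that the walk is likely to meet a step that is not fast. We use three facts: the level of a node varies little, the level of the walk rarely falls far, and the walk soon leaves any set of fast steps that has few nodes and similar levels.

\begin{lemma}[levels of a node]\label{lem:levels}
Suppose that $H\ge64n(nM+\ln(2+16nTM/H))$. Then the levels of the steps at any one node in rounds $t_0+1,\dots,t_0+T$ lie in an interval of length $H$.
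\end{lemma}

\begin{lemma}[no large fall]\label{lem:fall}
Start the walk in round $t_0+T$. The probability that it visits a step $\tau$ and afterwards a step $\sigma$, both after round $t_0$, with $\ell_\sigma\le\ell_\tau-H$, is at most $16nTM^2/H^2+(nT)^2e^{-H/2}$.
\end{lemma}

\begin{lemma}[exit time]\label{lem:exit}
There is an absolute constant $C_0\ge1$ with the following property. Let $H\ge C_0(nM+\ln n)$, let $Z$ be a set of fast steps that involves at most $k\le n$ nodes, and start the walk at $\tau^*\in Z$. Suppose that either
\begin{enumerate}
\item[(i)] the levels of $Z$ lie in an interval of length $3H$, or
\item[(ii)] $kM\le10^{-4}$, and the levels of $Z$ are at most $\ell_{\tau^*}+3H$.
\end{enumerate}
Then the expected number of rounds that the walk meets before it leaves $Z$ is at most $C_0kH/M$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:original}]
Start the walk at any step $\tau$ of round $t_0+T$. Stop it at the first step that is not fast, which happens in round $t_0$ at the latest. Say that it \emph{survives} if it reaches round $t_0$. By Lemma~\ref{lem:walk}(a),
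\begin{equation}\label{eq:survive}
v_\tau\le\tfrac34M+\tfrac14M\Pr[\text{the walk survives}].
\end{equation}
We give two choices of $T$ that make this probability at most $1/2$. In both, $C_1$ is a constant that is sufficiently large in terms of $C_0$.

First take $H=C_1(n^2M+n\ln(n+1/M))$ and $T=\lceil16C_0nH/M\rceil$. Then $nTM/H\le17C_0n^2$. So Lemmas~\ref{lem:levels} and~\ref{lem:exit} apply, and the probability in Lemma~\ref{lem:fall} is at most $1/4$.

Let \emph{band} $j$ consist of the fast steps of rounds $t_0+1,\dots,t_0+T$ with level in $[jH,(j+1)H)$. Let $Z_j$ be the union of bands $j-1$, $j$ and $j+1$, and let $k_j$ be the number of nodes it involves. By Lemma~\ref{lem:levels} a node meets at most two bands, and they are adjacent. Hence $\sum_jk_j\le4n$. Let $R_j$ be the number of rounds that the walk meets from its first visit to band $j$ until it leaves $Z_j$, with $R_j=0$ if there is no such visit. Lemma~\ref{lem:exit}(i) gives
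\[
\sum_j\EE[R_j]\le4C_0nH/M\le T/4.
\]
Suppose that the walk survives and never falls by $H$. After visiting band $j$ it can leave $Z_j$ for another band only upwards, and then it cannot return to band $j$. So $R_j$ counts every round in which it visits band $j$, and $\sum_jR_j\ge T$. By Markov's inequality, the walk survives with probability at most $1/4+1/4$.

If $nM\le10^{-4}$, we may instead take $H=C_1(n^2M+n\ln n)$ and $T=\lceil2C_0n^2H/M\rceil$. Lemma~\ref{lem:levels} applies again. Call the starting step a \emph{record}. Let the next record be the first fast step visited whose level exceeds that of the current record by more than $H$. Distinct records belong to distinct nodes, so there are at most $n$ of them. By Lemma~\ref{lem:exit}(ii) with $k=n$, the walk takes at most $C_0nH/M$ rounds in expectation to get from a record to the next one or to stop. Again it survives with probability at most $1/2$.

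By~\eqref{eq:survive} and its transposed version, $|v_\tau|\le7M/8$ throughout round $t_0+T$, for some
\[
T=O\left(n^3+\frac{n^2\min\{\log(n+1/M),\,n\log n\}}{M}\right).
\]
In the first round, each $|v_\tau|$ exceeds the largest preceding one by at most $\rho/2$. So we may begin with $M=n\rho/2$, and we are done once $M\le\eps/2$. Summing over the geometrically decreasing values of $M$ proves the theorem for $p=1$. For finite $p$, replace $\rho$ and $\eps$ by $p\rho$ and $p\eps$. The constants do not depend on $p$, so letting $p\to\infty$ proves the case $p=\infty$.
\end{proof}

Theorem~\ref{thm:original} also removes $w$ from the coefficient of $1/\eps$ in weak balancing.

\begin{corollary}\label{cor:weak}
Let $p=1$ and $0<\eps\le1$. The round-robin iteration reaches a point with $\|\nabla f\|_1\le\eps f$ within $O(n^3\log(n\log w)+n/\eps)$ rounds.
\end{corollary}

\begin{proof}
By the proof above, after $O(n^3\log(n\log w))$ rounds we have $\|u\|_\infty\le1/(4n)$ for good, and hence $f\le2f^*$. Scale so that $f^*=1$, and put $\Delta=f-1$. Consider a later round that decreases $\Delta$ by $\pi$. We argue as in~\cite{CAD}. Step $\tau$ balances its node and changes the weights of the incident arcs by $|c_\tau-r_\tau|$ in total. So at the end of the round,
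\[
\|\nabla f\|_1\le\sum_\tau|c_\tau-r_\tau|\le\Big(\pi\sum_\tau(\sqrt{c_\tau}+\sqrt{r_\tau})^2\Big)^{1/2}=O(\sqrt\pi).
\]
The last estimate holds because each weight changes by a bounded factor during the round. By Lemma~\ref{lem:ory}, $\pi=\Omega(\Delta^2/n^2)$, where $\Delta$ is taken at the end of the round. Thus $1/\Delta$ grows by $\Omega(1/n^2)$ per round, and $\Delta=O(n\eps)$ after $\lceil n/\eps\rceil$ such rounds. A round that ends with $\|\nabla f\|_1>\eps f$ has $\pi=\Omega(\eps^2)$, so only $O(n/\eps)$ further rounds can end that way.
\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}

The following bounds hold even if the order of the steps is optimized with full knowledge of the input.

\begin{theorem}\label{thm:lower}
Let $n\ge5$.
\begin{enumerate}
\item[(a)] Let $p\in[1,\infty]$ and $0<\eps\le\rho/12$. There is an irreducible matrix of order at most $n$ and imbalance at most $\rho$ for which every order needs $\Omega(n^3\log(\rho/\eps)+n^2/(p\eps))$ steps to reach strict $\eps$-balance.
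\item[(b)] Let $p=1$. There are irreducible matrices of order at most $n$ and imbalance $O(1/n)$ for which every order needs $\Omega(n^{3/2}/\eps)$ steps to reach weak $\eps$-balance, if $\eps\le n^{-3/2}/3$. Likewise, $\Omega(n^2/\eps)$ steps are needed for the $\ell_1$ form, if $\eps\le1/(3n)$.
\end{enumerate}
\end{theorem}

We use two constructions, one for each term of the bound.

\begin{lemma}[anchored cycle]\label{lem:cycle}
Let $N\ge4$ be even, $p\in[1,\infty]$ and $\rho>8\eps$. There is an irreducible matrix of order $N+1$ and imbalance $\rho$ for which every order needs $\Omega(N^3\log(\rho/\eps))$ steps to reach strict $\eps$-balance.
\end{lemma}

\begin{lemma}[two clusters]\label{lem:clusters}
Let $p=1$, let $q\ge2$ be even, and let $0<\lambda\le1/q$. There is an irreducible matrix of order $3q-1$, imbalance at most $12\lambda/11$ and total weight at most $4$, such that $\|\nabla f\|_1>2\lambda/e$ after every sequence of fewer than $q^2/\lambda$ steps.
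\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $q$ be the largest even number with $3q-1\le n$. For (a), Lemma~\ref{lem:cycle} gives the first term. If $11p\eps>1/q$, the first term is already of the order of the sum. Otherwise, take the matrix of Lemma~\ref{lem:clusters} with $\lambda=11p\eps$, and raise its entries to the power $1/p$. The result has imbalance at most $12\eps$ in $L_p$. Its strict $\eps$-balance means $\|\nabla f\|_1\le2p\eps f\le8p\eps<2\lambda/e$ for the matrix of the lemma. This gives the second term, and we use the harder of the two matrices.

For (b), weak $\eps$-balance implies $\|\nabla f\|_1\le4\sqrt n\,\eps$, and the $\ell_1$ form implies $\|\nabla f\|_1\le4\eps$. Apply Lemma~\ref{lem:clusters} with $\lambda=6\sqrt n\,\eps$ and $\lambda=6\eps$, respectively.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cycle}]
Take a directed cycle on the nodes $0,\dots,N-1$, with $N$ identified with $0$. Give the arc $(i,i+1)$ the weight $e^{h_i-h_{i+1}}$, where $h_i=\rho\,i(N-i)/2$. Join node $0$ to one extra node by two opposite arcs of weight $\Gamma$. As $\Gamma\to\infty$, every finite sequence of steps tends to the following process. The values $h_0=h_N=0$ are fixed, and a step at $0<i<N$ replaces $h_i$ by $(h_{i-1}+h_{i+1})/2$. The imbalance of $i$ is $|h_{i-1}-2h_i+h_{i+1}|$, which is initially $\rho$. There are finitely many sequences of each length, so it suffices to prove the bound for this process and take $\Gamma$ large.

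Steps preserve the concavity of $h$. So at any time, with $\eta=\max_ih_i$, we have $h_i\ge t_i:=\eta\min\{i,N-i\}/N$. Apply the next at most $N^3/32$ steps to $t$ as well. This preserves $h\ge t$. A step of size $d$ decreases $\sum_i(t_{i+1}-t_i)^2$ by $2d^2$, and this sum starts at $\eta^2/N$. By the Cauchy--Schwarz inequality, the steps change $\sum_it_i$ by at most $N\eta/8$. Since $\sum_it_i$ starts at $N\eta/4$, we still have $\max_ih_i\ge\eta/8$ afterwards.

Initially $\max_ih_i=\rho N^2/8$. Imbalance at most $\eps$ forces $h_i\le\eps\,i(N-i)/2\le\eps N^2/8$. Hence more than $j\lfloor N^3/32\rfloor$ steps are needed whenever $8^j<\rho/\eps$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:clusters}]
Take two sets $P$ and $Q$ of $q$ nodes each. Split each set into pairs, and join each pair by two opposite arcs of weight $1/q$. Add a path $z_1\to\dots\to z_{q-1}$ with arcs of weight $\lambda$. Add an arc of weight $\lambda/q$ from each node of $P$ to $z_1$, and from $z_{q-1}$ to each node of $Q$. Thus $q$ layers of arcs, each of weight $\lambda$, lead from $P$ to $Q$. The imbalance is at most $\lambda$, and the total weight is $2+q\lambda\le3$. This matrix is reducible, but it has no zero row or column, so all steps are defined.

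Suppose that $K$ steps lead to a point $x$ with $\|\nabla f\|_1\le2\lambda/e$. Each layer consists of all the arcs that cross some cut, so its weight is at most $\|\nabla f\|_1/2\le\lambda/e$. Apply Jensen's inequality to the first and last layers, and add the logarithms over all layers. We find that the average of $x$ over $Q$ exceeds its average over $P$ by at least $q$. So the sizes $v$ of the steps at nodes of $P\cup Q$ satisfy $\sum|v|\ge q^2$.

The product of the two weights in a pair never changes. Hence $f\ge2$ always, and $\sqrt{c_ir_i}\ge1/q$ for $i\in P\cup Q$. A step of size $v$ at such a node decreases $f$ by
\[
\sqrt{c_ir_i}\,(e^{v/2}-e^{-v/2})^2\ge v^2/q.
\]
Therefore $\sum v^2\le q^2\lambda$, and the Cauchy--Schwarz inequality gives $K\ge q^2/\lambda$.

So each of the finitely many shorter sequences ends with $\|\nabla f\|_1>2\lambda/e$. By continuity, this remains true when the zero entries off the diagonal are replaced by a sufficiently small positive number.
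\end{proof}

\section{Proofs}\label{sec:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:walk}]
Put $\alpha'_\tau=\ln(W/r_\tau)$, so that $2v_\tau=\alpha_\tau+\alpha'_\tau$. By~\eqref{eq:sums},
\[
e^{-\alpha_\tau}=\EE_\tau[e^{-v_\sigma}\mid\text{in-move}],\qquad
e^{-\alpha'_\tau}=\EE_\tau[e^{-v_\sigma}\mid\text{out-move}].
\]
Hence $|\alpha_\tau|,|\alpha'_\tau|\le M$. Jensen's inequality gives $\alpha_\tau\le\EE_\tau[v_\sigma\mid\text{in-move}]$ and $\alpha'_\tau\le\EE_\tau[v_\sigma\mid\text{out-move}]$. This proves (a) and the claims about $\xi$ in (b). It also proves (d), because $\alpha_\tau\ge2v_\tau-M$.

An in-move has $\beta_e=b_{ji}e^{2v_\sigma}$ and an out-move has $\beta_e=b_{ij}$. The formula for $P_e$ follows in both cases. For (c), each arc at the node of $\tau$ gives exactly one move into $\tau$. Right after step $\tau$ these arcs weigh $2\sqrt{c_\tau r_\tau}$ in total, and multiplying by $e^{v_\tau}$ gives $2c_\tau$.
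\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:levels}]
Let $x$ be the point at the end of round $t_0$, so $\|u(x)\|_\infty\le M$. Put $\delta=\min\{M,H/(8nT)\}$. Starting from $x$, perform steps of size greater than $\delta$ as long as one exists. By Lemma~\ref{lem:disp} and the hypothesis on $H$, this auxiliary process stops, at a point $y$ with $x_i\le y_i\le x_i+H/8$ and $u_i(y)\le\delta$ for all $i$.

By monotonicity, if $z_i\le y_i+s$ for all $i$, then after any one step from $z$ we have $z_i\le y_i+s+\delta$ for all $i$. So during the $nT$ steps of the round-robin iteration, no coordinate exceeds its value at $x$ by more than $H/8+nT\delta\le H/4$. The transposed argument bounds the coordinates from below. Thus every arc weight, and hence every column sum, stays within a factor $e^{H/2}$ of its value at $x$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fall}]
The walk makes at most $nT$ moves before it enters round $t_0$. By Lemma~\ref{lem:walk}(b), the running sum of their increments is a martingale plus a non-decreasing process, and the martingale has conditional variance at most $M^2$ per move. By Kolmogorov's inequality, the martingale stays in $(-H/4,H/4)$ except with probability $16nTM^2/H^2$. When it does, the increments along every segment of the walk sum to at least $-H/2$.

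Fix steps $\tau$ and $\sigma$ with $\ell_\sigma\le\ell_\tau-H$. Consider a path $\tau=\tau^0,\tau^1,\dots,\tau^s=\sigma$ with moves $e_1,\dots,e_s$. By Lemma~\ref{lem:walk}(b),
\[
\prod_lP_{e_l}e^{\xi_{e_l}}=\prod_l\frac{\beta_{e_l}}{2c_{\tau^{l-1}}}=\frac{c_\sigma}{c_\tau}\prod_l\frac{\beta_{e_l}}{2c_{\tau^l}}.
\]
By Lemma~\ref{lem:walk}(c), the factors of the last product are the transition probabilities of a walk that goes forward in time from $\sigma$. So these products sum to at most $1$ over all paths. It follows that the paths from $\tau$ to $\sigma$ whose increments sum to at least $-H/2$ have total probability at most $e^{H/2}c_\sigma/c_\tau\le e^{-H/2}$. A union bound over the at most $(nT)^2$ pairs completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exit}]
Kill the walk when it reaches a step outside $Z$. Let $\mu_\sigma$ be the probability that it visits $\sigma$ alive, so $\mu_\sigma=0$ outside $Z$. For a move $e$ out of $\tau$ put $\mu_e=\mu_\tau P_e$.

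For $s\ge0$, let \emph{block} $s$ consist of the $n$ consecutive steps that begin with $\tau^*-sn$. A block has one step at each node, and a move either stays in its block or goes to the next one. The number of rounds met by the walk exceeds the number of blocks met by at most one, so we count blocks. We apply the estimates below only to blocks that lie entirely after round $t_0$, since at most one other block can meet $Z$.

For $\theta\in(0,1]$ define
\[
\psi_\sigma=\mu_\sigma^{1+\theta}(2c_\sigma)^{-\theta},\qquad\psi_e=\mu_e^{1+\theta}\beta_e^{-\theta},
\]
and let $\Psi_s$ be the sum of $\psi_e$ over the moves from block $s-1$ to block $s$. The moves within a block cancel in the identity
\begin{equation}\label{eq:balance}
\Psi_s-\Psi_{s+1}=\sum_{\sigma\in\text{block }s}\Big(\sum_{e\text{ into }\sigma}\psi_e-\sum_{e\text{ out of }\sigma}\psi_e\Big)\qquad(s\ge1).
\end{equation}
Lemma~\ref{lem:walk}(c) with Jensen's inequality, and Lemma~\ref{lem:walk}(b), give respectively
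\begin{equation}\label{eq:merge}
\sum_{e\text{ into }\sigma}\psi_e\ge\psi_\sigma\quad(\sigma\ne\tau^*),\qquad
\sum_{e\text{ out of }\sigma}\psi_e=\psi_\sigma\,\EE_\sigma[e^{-\theta\xi}].
\end{equation}
We will use $e^{-a}\le1-a+a^2$ for $|a|\le1$.

\paragraph{Case 1: $kM\le10^{-4}$.}
Under either hypothesis, the levels of $Z$ are at most $\ell_{\tau^*}+3H$. Take $\theta=1$ and put $g_\sigma=\mu_\sigma/(2c_\sigma)$. Fix a block $s\ge1$, and let $N=\sum_\sigma\psi_\sigma=\sum_\sigma2c_\sigma g_\sigma^2$, summed over the block.

We first bound the cuts of the block from below. Each arc gives exactly one move $e$ within the block. Give the arc the weight $\hat b_e$, and identify each node with its step in the block. Let $\sigma\in Z$. Arcs that join $\sigma$ to later nodes have the weight they had just after step $\sigma$, and arcs that join it to earlier nodes have the weight they had just before. Since the node is balanced just after the step, its in-weight exceeds its out-weight by at least $1-e^{-v_\sigma}\ge M/2$ times the weight of the arcs that join it to earlier nodes.

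Sum this over a subset $U$ of $Z$ in the block. The total weight $\cut(U)$ of the arcs entering or leaving $U$ then satisfies $\cut(U)\ge\frac M2\ins(U)$. The in-weight of $\sigma$ is at least $e^{-M}c_\sigma\ge c_\sigma/2$, so $\sum_{\sigma\in U}c_\sigma/2\le2\,\ins(U)+\cut(U)$. Therefore
\[
\cut(U)\ge\frac M{10}\sum_{\sigma\in U}c_\sigma .
\]

List the values of $g$ on the steps of $Z$ in the block as $g_1\ge\dots\ge g_{k'}$, where $k'\le k$, and put $g_{k'+1}=0$. Let $U_j$ consist of the first $j$ of these steps, and let $d_j=g_j-g_{j+1}$. The Cauchy--Schwarz inequality gives $g_i^2\le k\sum_{j\ge i}d_j^2$. Summing over the moves $e:\tau\to\sigma$ within the block, we get
\begin{equation}\label{eq:poincare}
\sum_e\hat b_e(g_\tau-g_\sigma)^2\ge\sum_j\cut(U_j)\,d_j^2\ge\frac M{10}\sum_ic_i\sum_{j\ge i}d_j^2\ge\frac{MN}{20k}.
\end{equation}

A move $e:\tau\to\sigma$ has $\mu_e/\beta_e=g_\tau e^{-\xi_e}$. For $\sigma\in Z$, the $\beta$-weighted average of these ratios is $g_\sigma$. For $\sigma\notin Z$, we have $g_\sigma=0$. In both cases,
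\[
\sum_{e\text{ into }\sigma}\psi_e-\psi_\sigma=\sum_{e:\tau\to\sigma}\beta_e\,(g_\tau e^{-\xi_e}-g_\sigma)^2 .
\]
Keep only the moves within the block, and use the estimates
\[
(g_\tau e^{-\xi_e}-g_\sigma)^2\ge\tfrac12(g_\tau-g_\sigma)^2-4M^2g_\tau^2,\qquad
\beta_e\ge\tfrac12\hat b_e,\qquad\sum_{e\text{ out of }\tau}\beta_e\le4c_\tau .
\]
Also $\EE_\sigma[e^{-\xi}]\le1+M^2$. Then~\eqref{eq:balance}--\eqref{eq:poincare} yield
\[
\Psi_s-\Psi_{s+1}\ge\Big(\frac M{80k}-9M^2\Big)N\ge\frac{MN}{160k}.
\]
By~\eqref{eq:merge}, $\Psi_{s+1}\le2N$. Hence $\Psi_{s+1}\le\Psi_s/(1+M/(320k))$, and $\Psi_1\le1/c_{\tau^*}$.

The moves that enter $Z$ in block $s+1$ have $\sum_e\beta_e\le2ke^{3H}c_{\tau^*}$. By the Cauchy--Schwarz inequality, the walk enters this block alive with probability at most
\[
\big(2ke^{3H}c_{\tau^*}\Psi_{s+1}\big)^{1/2}\le(2ke^{3H})^{1/2}\Big(1+\frac M{320k}\Big)^{-s/2}.
\]
So the expected number of blocks it meets is $O(k(H+\ln k)/M)=O(kH/M)$.

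\paragraph{Case 2: $kM>10^{-4}$.}
Now hypothesis (i) holds. Scale the matrix so that $1\le2c_\sigma\le e^{3H}$ on $Z$, which does not affect the walk. Take $\theta=1/H$. For large $C_0$ we have $\theta\le1$ and $\theta M\le1$. We will construct a walk that prefers in-moves, and yet visits each step with about the same probability as the original walk.

Run two independent copies of the killed walk, processing the steps in decreasing order, and put a mark on one copy. Suppose that both copies are at $\tau\in Z$, the marked copy draws an out-move, and the other draws an in-move. Then transfer the mark with probability $\kappa_\tau$, to be chosen below. Let $\nu_\tau$ be the probability that the mark visits $\tau$ alive. The mark is always on one of the two copies, so $0\le\nu_\tau\le2\mu_\tau$. Both copies visit $\tau$ with probability $\mu_\tau^2$. Hence the mark takes a move $e$ out of $\tau$ with probability
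\[
\nu_e=(\nu_\tau\pm\kappa_\tau\mu_\tau^2/2)P_e,
\]
with the plus sign for in-moves.

Put $\tilde\mu=(\mu+\nu)/2$, so that $\mu_\tau/2\le\tilde\mu_\tau\le3\mu_\tau/2$. Then $\tilde\mu_e=\tilde\mu_\tau(1\pm z_\tau)P_e$, where $z_\tau=\kappa_\tau\mu_\tau^2/(4\tilde\mu_\tau)$ if $\mu_\tau>0$. Every value of $z_\tau$ in $[0,\mu_\tau/6]$ is available. Choose $\kappa_\tau$ so that
\[
z_\tau=\min\{\mu_\tau,M\}/8 .
\]

Define $\tilde\psi$ and $\tilde\Psi$ from $\tilde\mu$ as before. Equation~\eqref{eq:balance} and the first part of~\eqref{eq:merge} remain valid. Fix $\tau\in Z$ with $\mu_\tau>0$, and write $z=z_\tau$ and $\alpha=\alpha_\tau$. By Lemma~\ref{lem:walk}(b) and (d),
\begin{align*}
\frac1{\tilde\psi_\tau}\sum_{e\text{ out of }\tau}\tilde\psi_e
&\le\tfrac12(1+z)^{1+\theta}(1-\theta\alpha+\theta^2M^2)+\tfrac12(1-z)^{1+\theta}(1+\theta\alpha+\theta^2M^2)\\
&\le(1+\theta z^2)(1+\theta^2M^2)-\theta\alpha z\\
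&\le1+\theta^2M^2-\theta Mz/4 .
\end{align*}
The second line uses $(1\pm z)^{1+\theta}\le(1\pm z)(1\pm\theta z)$ and $(1+z)^{1+\theta}-(1-z)^{1+\theta}\ge2z$. The third uses $\alpha\ge M/2$ and $z\le M/8$. Thus $\tilde\Psi_1\le2$, and
\begin{equation}\label{eq:drift}
\tilde\Psi_{s+1}-\tilde\Psi_s\le\theta M\sum_{\tau\in\text{block }s}\tilde\psi_\tau\,(\theta M-z_\tau/4).
\end{equation}

Suppose that the original walk enters block $S+1$ alive with probability greater than $1/2$. Fix $1\le s\le S$, and let $X$ be the sum of $\mu_\tau$ over block $s$. Then $X\ge1/2$. At most $k$ terms are non-zero, so the steps with $\mu_\tau\ge1/(4k)$ contribute at least $X/2$. For these steps $z_\tau\ge10^{-4}/(8k)$, and
\[
\tilde\psi_\tau\ge\tfrac12\mu_\tau(8k)^{-\theta}e^{-3}\ge\tfrac12e^{-4}\mu_\tau ,
\]
because $H\ge\ln(8n)$. For all steps, $\tilde\psi_\tau\le3\mu_\tau$. So there is an absolute constant $a>0$ such that the right side of~\eqref{eq:drift} is at most $\theta MX(3\theta M-a/k)$. If $C_0\ge6/a$, this is at most $-a\theta M/(4k)$. Since $\tilde\Psi_{S+1}\ge0$, we conclude that $S\le8kH/(aM)$.

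Thus, from any starting step in $Z$, the walk leaves $Z$ within $O(kH/M)$ blocks with probability at least $1/2$. By the Markov property, the expected number of blocks it meets is $O(kH/M)$. The implied constants in both cases are absolute, so a large enough $C_0$ completes the proof.
\end{proof}

\end{document}
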